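\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rk}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\newcommand{\vip}{\vskip.2cm}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}

\title[Online matching of an i.i.d. sample]
{On the cost of matching an i.i.d. sample online in an arbitrary metric space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider $N$ servers in a metric space and $N$ i.i.d. requests, each of which has to be matched to a
free server as soon as it arrives. We show that a simple rule, which does not know the law of the
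requests, has an expected cost at most $57$ times that of the best matching in hindsight.
This answers a question of Gupta, Guruganesh, Peng and Wajc, who obtained the ratio
$O((\log\log\log N)^2)$ for a known law. When the cost is the $p$-th power of the distance, we find the
order of the best possible ratio for all $p$. For the quadratic cost, where this ratio is unbounded,
we determine the optimal online cost of every instance up to a universal factor.
The proofs rest on a multiscale comparison between the Wasserstein errors of empirical measures of
different sizes.
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Notation}

Let $(E,d)$ be a complete separable metric space, let $p\geq 1$ and let $\cP_p(E)$ be the set of
probability measures on $E$ with a finite moment of order $p$. For $\mu,\nu\in\cP_p(E)$, we put
$$
\cT_p(\mu,\nu):=\inf_\xi \int_{E\times E} d(x,y)^p\,\xi(dx,dy)
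\quad\hbox{and}\quad \cW_p(\mu,\nu):=\cT_p(\mu,\nu)^{1/p},
$$
where $\xi$ runs over the couplings of $\mu$ and $\nu$. We write $\|Z\|_p:=\E[|Z|^p]^{1/p}$ for a real
random variable $Z$. Throughout, $(X_t)_{t\geq 1}$ is an i.i.d. sequence with law $\mu\in\cP_p(E)$, and
$$
\mu_k:=\frac1k\sum_{t=1}^k\delta_{X_t},\qquad e_p(k):=\|\cW_p(\mu_k,\mu)\|_p .
$$

We are given $N$ points $s_1,\dots,s_N$ of $E$, the {\it servers}. They need not be distinct, and no
relation between them and $\mu$ is assumed. The {\it requests} $X_1,\dots,X_N$ are revealed one at a
time. An {\it online algorithm} $\cA$ produces a permutation $(I_1,\dots,I_N)$ of $\{1,\dots,N\}$ such that
$I_t$ is a measurable function of $X_1,\dots,X_t$ and of a random seed independent of the requests.
Unless we say otherwise, these functions may depend on $\mu$. We call
$F_t:=\{1,\dots,N\}\setminus\{I_1,\dots,I_{t-1}\}$ the set of servers that are free when $X_t$ arrives.
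The cost of $\cA$ and the offline cost are
$$
\cC_p(\cA):=\E\Big[\sum_{t=1}^N d(X_t,s_{I_t})^p\Big]\quad\hbox{and}\quad
\OPT_p:=\E\Big[\min_{\pi}\sum_{i=1}^N d(X_{\pi(i)},s_i)^p\Big],
$$
the minimum being over all permutations. Of course $\cC_p(\cA)\geq\OPT_p$. The problem is to bound the
{\it competitive ratio} $\cC_p(\cA)/\OPT_p$, uniformly in the space, the servers and the law.
The classical case is $p=1$. It contains the exponents $p\in(0,1)$, for which $d^p$ is itself a distance.

\subsection{Competitive ratios}

All our upper bounds are achieved by the following rule, which uses no information on $\mu$ and solves
one finite transportation problem per request.

\begin{defi}\label{rule}
When $X_t$ arrives, the algorithm $\cA_*$ computes a coupling $\xi_t$ of $\mu_t$ and of the uniform law on
$F_t$ which minimizes $\sum_{x,i} d(x,s_i)^p\xi_t(x,i)$. Ties are broken in a way that depends only on
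$(\mu_t,F_t)$, say by taking the minimizer of least Euclidean norm. It then chooses $I_t=i$ with
probability $\xi_t(X_t,i)/\mu_t(\{X_t\})$, using fresh randomness.
\end{defi}

\begin{thm}\label{mainratio}
Let $p\geq 1$. There is a constant $C$, depending only on $p$, such that for any space $(E,d)$, any
$\mu\in\cP_p(E)$, any $N\geq 1$ and any servers $s_1,\dots,s_N$,
$$
\cC_p(\cA_*)\leq \OPT_p\times\left\{\begin{array}{ll}
57 & \hbox{if $p=1$},\\[3pt]
C & \hbox{if $p\in(1,2)$},\\[3pt]
C\log(1+N) & \hbox{if $p=2$},\\[3pt]
CN^{p/2-1} & \hbox{if $p>2$}.
\end{array}\right.
$$
\end{thm}

We have not tried to optimize the constants, but none of the orders of magnitude can be improved, even by
an algorithm that knows $\mu$. To see this, take $E=[0,1]$, $\mu$ uniform and $s_i=i/N$. The increasing
matching moves each request by at most $\sup_x|\mu_N([0,x])-x|$, so that $\OPT_p\leq CN^{1-p/2}$ by the
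Dvoretzky-Kiefer-Wolfowitz inequality. Let $\cA$ be any online algorithm.

\vip

(a) The last free server is independent of $X_N$, whence $\cC_p(\cA)\geq 2^{-p}/(p+1)$. For $p>2$, the
ratio is thus at least $cN^{p/2-1}$.

\vip

(b) Comparing the means of $\mu_k$ and $\mu$ gives $e_2(k)^2\geq 1/(12k)$. By Theorem \ref{mainopt} below,
the ratio is at least $c\log(1+N)$ when $p=2$.

\vip

The assumption that the requests are i.i.d. is also needed, already for $p=1$.

\vip

(c) If a fixed unknown set of requests is presented in uniformly random order, the best ratio is of
order $\log N$, see Raghvendra \cite{r}. Theorem \ref{mainratio} therefore separates this model from that of
i.i.d. requests with unknown law.

\vip

(d) If the requests are independent with different laws, a ratio of order $\sqrt{\log N}$ may be
unavoidable even on the line. This is how the lower bound of Peserico-Scquizzato \cite{ps} is obtained.

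\subsection{The optimal online cost}

When $p=2$, the offline cost is no longer the right measure of what can be done online. Our second result
identifies the right one.

\begin{thm}\label{mainopt}
Let $p\in[1,2]$. There is a constant $c>0$, depending only on $p$, such that for any space $(E,d)$, any
$\mu\in\cP_p(E)$, any $N\geq 1$ and any servers $s_1,\dots,s_N$,
$$
c\,\Gamma_p\leq \inf_{\cA}\cC_p(\cA)\leq \cC_p(\cA_*)\leq 6\,\Gamma_p,\quad\hbox{where}\quad
\Gamma_p:=\OPT_p+\sum_{k=1}^N\E[\cT_p(\mu_k,\mu)].
$$
The infimum is over all online algorithms, including those that know $\mu$.
\end{thm}

Thus, for the quadratic cost, $\cA_*$ is within a universal factor of the best online algorithm on
{\it each} instance. Assume for example that the servers form a second $N$-sample of $\mu$, independent of
the requests. We may apply the theorem conditionally on the servers. The mean offline cost is at most
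$4Ne_2(N)^2$ and $e_2$ is nonincreasing, so the mean optimal online cost is of order
$\sum_{k\leq N}e_2(k)^2$. If $\mu$ is uniform on the unit square, $e_2(k)^2$ is of order $\log(1+k)/k$, see
Ajtai-Koml\'os-Tusn\'ady \cite{akt} and Ambrosio-Stra-Trevisan \cite{ast}. The optimal online cost is then
of order $(\log N)^2$, against $\log N$ offline.

\subsection{Moment estimates}

Theorem \ref{mainratio} is deduced from a property of empirical measures which may be useful elsewhere:
between any two sample sizes, the Wasserstein error cannot decrease faster than in the central limit
theorem, up to a constant.

\begin{thm}\label{mainmom}
Let $p\geq 1$. For any space $(E,d)$, any $\mu\in\cP_p(E)$ and any $1\leq k\leq N$,
$$
e_p(N)\leq e_p(k)\leq 7p\,\sqrt{N/k}\;e_p(N).
$$
\end{thm}

The exponent $1/2$ is attained by the uniform law on $[0,1]$. When $p=1$, Jensen's inequality and the
Kantorovich duality immediately give $e_1(k)\leq (N/k)e_1(N)$, but this only leads to a competitive ratio of
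order $\log N$.

\subsection{Comments}

Online metric matching was introduced by Kalyanasundaram-Pruhs \cite{kp} and Khuller-Mitchell-Vazirani
\cite{kmv}, who showed that the best deterministic ratio for arbitrary requests (and $p=1$) is $2N-1$.
Bansal-Buchbinder-Gupta-Naor \cite{bbgn} reached $O((\log N)^2)$ with a randomized algorithm, and
Raghvendra \cite{r} settled the random order model.

\vip

The closest work is that of Gupta-Guruganesh-Peng-Wajc \cite{ggpw}. For $p=1$ and i.i.d. requests with a
{\it known} law, they proved a ratio $O((\log\log\log N)^2)$ in general and a constant ratio on trees, and
they left open whether a constant is possible in every metric space. To our knowledge, theirs was the best
general bound, and nothing better than the $O(\log N)$ of \cite{r} was available for an unknown law.
Constant ratios have since been obtained in the cube $[0,1]^n$ for requests with bounded densities, by
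Yang-Yu \cite{yy} when $n\geq 3$ and by Li-Vitercik-Yang \cite{lvy} when $n\ne 2$. The latter allow different
laws and need only one sample of each. Kanoria \cite{k} studied uniform points in the cube by means of
dyadic partitions. Chen-Kanoria-Kumar-Zhang \cite{ckkz} treated general costs, with i.i.d. servers and a
request law that can be simulated. They express the cost of their policy as a sum of offline costs, as in
our Proposition \ref{upper}, and show that it is optimal up to logarithmic factors in several Euclidean
settings. The lower bound of Theorem \ref{mainopt} loses no such factor and needs no assumption on the space
or on the law, beyond the moment condition.

\vip

The rule $\cA_*$ combines two known devices. Serving each request so that the free servers remain a
uniformly random subset is the principle of \cite{ggpw}, see also Holden-Peres-Zhai \cite{hpz} and
\cite{ckkz}. Solving an offline problem on the requests seen so far, and using that the last one is a
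uniform choice among them, is borrowed from Kesselheim-Radke-T\"onnis-V\"ocking \cite{krtv}.

\vip

Our analysis shares some features with the method of Fournier-Guillin \cite{fg}, which develops an idea of
Dereich-Scheutzow-Schottstedt \cite{dss}. There, $\cT_p(\mu_N,\mu)$ is bounded by a sum over dyadic scales.
Each scale involves only the numbers of points in the cells of a partition, and these numbers fluctuate like
the square roots of their means. We also use dyadic scales (of sample sizes) and cell counts, with two differences. First, since there are no cubes in
$E$, the cells at scale $k$ are $2k$ pieces of $\mu$ with equal masses, supplied by an optimal coupling.
Second, we do not estimate the contribution of a scale through the diameters of the cells, because this
already loses a factor $\sqrt{\log N}$ in the square when $p=1$. We use the fluctuations of the counts in the
opposite direction: they force an $N$-sample to pay a fraction of order $\sqrt{k/N}$ of this contribution,
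whatever its value is. The sum over the scales is then geometric.

\vip

We do not treat the case of more servers than requests, and we do not know whether the lower bound of
Theorem \ref{mainopt} holds for $p>2$.

\subsection{Plan of the paper}

Section \ref{coup} contains the multiscale bound and two inequalities on mixtures of measures.
In Section \ref{mom}, we study the cell counts and prove Theorem \ref{mainmom}. The algorithm $\cA_*$ is
analysed in Section \ref{up}, which gives Theorem \ref{mainratio}. Section \ref{low} deals with arbitrary
algorithms when $p=2$ and completes the proof of Theorem \ref{mainopt}.

\section{Coupling}\label{coup}

We use the following classical facts, see Villani \cite[Chapters 1, 4 and 6]{v}. Optimal couplings exist,
two couplings with a common marginal can be glued, and $\cW_p$ is a distance on $\cP_p(E)$. Moreover, $\cT_p$
is convex: for random probability measures $\rho,\rho'$,
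\begin{equation}\label{conv}
\cT_p(\E[\rho],\E[\rho'])\leq \E[\cT_p(\rho,\rho')].
\end{equation}

Here is our substitute for one level of a dyadic partition.

\begin{nota}\label{split}
For $k\geq 1$, a $k$-splitting of $\mu$ is a family $(\nu_1,\dots,\nu_{2k})$ of probability measures on $E$,
called cells, such that $\mu=(2k)^{-1}\sum_{j=1}^{2k}\nu_j$. A half is a subset $h$ of $\{1,\dots,2k\}$ with
$k$ elements, and we set $\nu_h:=k^{-1}\sum_{j\in h}\nu_j$. With $H$ a uniformly distributed half, we define
$$
\cD_p(k):=\sup\big\{\|\cW_p(\nu_H,\mu)\|_p\;:\;(\nu_1,\dots,\nu_{2k})\hbox{ is a $k$-splitting of }\mu\big\}.
$$
\end{nota}

Since $\nu_h\leq 2\mu$, we have $\nu_h\in\cP_p(E)$ and $\cD_p(k)<\infty$.

\begin{lem}\label{scales}
The sequence $e_p$ is nonincreasing and, for all $k\geq 1$ and $r\geq 0$,
$$
e_p(k)\leq e_p(2^rk)+\sum_{i=0}^{r-1}\cD_p(2^ik).
$$
\end{lem}

\begin{proof}
The measure $\mu_{k+1}$ is the average of the $k+1$ empirical measures obtained by deleting one point, so that
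$e_p(k+1)\leq e_p(k)$ by \eqref{conv}. For the second claim, it is enough to treat $r=1$.

Fix $x_1,\dots,x_{2k}\in E$ and put $\rho:=(2k)^{-1}\sum_{j=1}^{2k}\delta_{x_j}$ and
$\rho_h:=k^{-1}\sum_{j\in h}\delta_{x_j}$. Disintegrating an optimal coupling of $\rho$ and $\mu$, we get a
$k$-splitting of $\mu$ such that
$$
\cT_p(\rho,\mu)=\frac1{2k}\sum_{j=1}^{2k}c_j,\quad\hbox{where}\quad c_j:=\int_E d(x_j,y)^p\nu_j(dy).
$$
For each half $h$, we have $\cT_p(\rho_h,\nu_h)\leq k^{-1}\sum_{j\in h}c_j$. As $\P(j\in H)=1/2$, this gives
$\E[\cT_p(\rho_H,\nu_H)]\leq\cT_p(\rho,\mu)$. By the triangle inequality,
$$
\|\cW_p(\rho_H,\mu)\|_p\leq \cW_p(\rho,\mu)+\cD_p(k),
$$
where only $H$ is random. We now take the norm of both sides in $L^p(\mu^{\otimes 2k})$. A uniform half of a
$2k$-sample of $\mu$, chosen independently of it, is a $k$-sample of $\mu$. Hence
$e_p(k)\leq e_p(2k)+\cD_p(k)$.
\end{proof}

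We next show how to turn a coupling which moves $\mu$ a little towards $\nu$ into a coupling of $\mu$ and
$\nu$. Point (a) is a metric counterpart of the comparison between $\cW_p$ and a negative Sobolev norm, see
Peyre \cite{p} and Ledoux \cite{l}. Point (b) will only be needed in Section \ref{low}. It uses forward and
backward martingales, in the manner of Lyons-Zheng \cite{lz} and Naor-Peres-Schramm-Sheffield \cite{npss}.

\begin{lem}\label{dil}
Let $\mu,\nu\in\cP_p(E)$, let $\lambda\in(0,1]$ and set $\rho:=(1-\lambda)\mu+\lambda\nu$.

(a) It holds that $\cW_p(\mu,\nu)\leq (p/\lambda)\,\cW_p(\mu,\rho)$.

(b) Assume that $p=2$. Let $(U,V,A,B)$ be a random element of $E^2\times[0,\infty)^2$ such that $U$ has law
$\mu$, $V$ has law $\rho$, $A$ and $B$ are square integrable and $d(U,V)\leq A+B$. Then
$$
\cW_2(\mu,\nu)\leq \frac2\lambda\Big(\|\E[A|U]\|_2+\|\E[B|V]\|_2\Big)
+\frac1{\sqrt\lambda}\Big(\|A\|_2+\|B\|_2\Big).
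$$
\end{lem}

\begin{proof}
For $u\geq 0$ an integer, put $\theta_u:=(1-\lambda)^u$, with $\theta_0=1$, and
$\rho_u:=\theta_u\mu+(1-\theta_u)\nu$. Then $\rho_0=\mu$ and
\begin{equation}\label{step}
\rho_{u+1}=\theta_u\rho+(1-\theta_u)\nu .
\end{equation}
By \eqref{conv}, $\cT_p(\rho_u,\nu)\leq\theta_u\cT_p(\mu,\nu)\to 0$. It thus suffices to bound
$\cW_p(\mu,\rho_R)$ uniformly in $R\geq 1$. We will use that $\sum_{u\geq 0}\theta_u=1/\lambda$ and that
$\sum_{u\geq 0}\theta_u^{1/p}\leq p/\lambda$, because $(1-\lambda)^{1/p}\leq 1-\lambda/p$.

\vip

{\bf Step 1.} By \eqref{conv} and \eqref{step}, $\cW_p(\rho_u,\rho_{u+1})\leq\theta_u^{1/p}\cW_p(\mu,\rho)$.
Summing over $u$ proves (a).

\vip

{\bf Step 2.} We turn to (b). Let $Q_u$ be the law of the quadruple obtained by tossing a coin and taking,
with probability $\theta_u$, a copy of $(U,V,A,B)$, and otherwise $(Y,Y,0,0)$ with $Y$ of law $\nu$. By
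\eqref{step}, its first two marginals are $\rho_u$ and $\rho_{u+1}$. We can therefore build inductively
$Z_0,(A_0,B_0,Z_1),\dots,(A_{R-1},B_{R-1},Z_R)$ such that $(Z_u,Z_{u+1},A_u,B_u)$ has law $Q_u$ and such that,
given $Z_u$, the triple $(A_u,B_u,Z_{u+1})$ is independent of all the earlier variables. Then
$$
\cW_2(\mu,\rho_R)\leq\|d(Z_0,Z_R)\|_2\leq\Big\|\sum_{u<R}A_u\Big\|_2+\Big\|\sum_{u<R}B_u\Big\|_2 .
$$

Set $\bar A_u:=\E[A_u|Z_u]$. Conditioning also on the coin can only increase the $L^2$-norm, so that
$\|\bar A_u\|_2\leq\theta_u^{1/2}\|\E[A|U]\|_2$. The variables $A_u-\bar A_u$ are martingale differences, and
$\|A_u-\bar A_u\|_2^2\leq\|A_u\|_2^2=\theta_u\|A\|_2^2$. Consequently,
$$
\Big\|\sum_{u<R}A_u\Big\|_2\leq \sum_{u<R}\|\bar A_u\|_2+\Big(\sum_{u<R}\|A_u-\bar A_u\|_2^2\Big)^{1/2}
\leq\frac2\lambda\|\E[A|U]\|_2+\frac{\|A\|_2}{\sqrt\lambda}.
$$

Set now $\bar B_u:=\E[B_u|Z_{u+1}]$. Given $Z_{u+1}$, the variable $B_u$ is independent of
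$(A_v,B_v,Z_{v+1})_{v>u}$. Hence the variables $B_u-\bar B_u$ are martingale differences in reversed time, and
the same computation bounds $\|\sum_{u<R}B_u\|_2$ by $(2/\lambda)\|\E[B|V]\|_2+\|B\|_2/\sqrt\lambda$.
\end{proof}

\section{Moment estimates}\label{mom}

When $m$ points are thrown into $2k$ cells, the most populated half of the cells receives an excess of order
$\sqrt{m/k}$ points per cell. The next lemma records what this says about the law of each point.

\begin{lem}\label{counts}
Let $1\leq k\leq m$ and let $(\nu_1,\dots,\nu_{2k})$ be a $k$-splitting of $\mu$. There exist a number
$\lambda\in[\frac12\sqrt{k/m},1]$, some i.i.d. random variables $Y_1,\dots,Y_m$ with law $\mu$ and a uniformly
distributed half $H$ such that, for each $t\leq m$, the conditional law of $Y_t$ given $H$ is
$(1-\lambda)\mu+\lambda\nu_H$.
\end{lem}

\begin{proof}
Let $(J_t,Y_t)_{t\leq m}$ be i.i.d., with $J_t$ uniform on $\{1,\dots,2k\}$ and $Y_t$ of law $\nu_{J_t}$ given
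$J_t$. Each $Y_t$ has law $\mu$. Put $M_j:=\#\{t\leq m: J_t=j\}$ and let $H$ consist of the $k$ indices with the
largest counts, ties being broken by an independent uniform ordering of $\{1,\dots,2k\}$.

The construction is invariant under the permutations of the cells and under those of the times. Hence $H$ is
uniform, and $\P(J_t=j|H=h)$ depends only on whether $j\in h$ or not. We may write its two values as
$(1+\lambda)/(2k)$ and $(1-\lambda)/(2k)$, where
$$
\lambda=\P(J_1\in H)-\P(J_1\notin H)=\frac1m\,\E\Big[\sum_{j\in H}M_j-\sum_{j\notin H}M_j\Big]\leq 1 .
$$
Given $J_t$, the point $Y_t$ is independent of $H$, so that its conditional law given $H$ is indeed
$(1-\lambda)\mu+\lambda\nu_H$.

It remains to bound $\lambda$ from below. We compare $H$ with a half containing a most populated cell of each
pair $\{2i-1,2i\}$. This gives $\lambda\geq (k/m)\E[|Z|]$, where $Z:=M_1-M_2$. This variable is a sum of $m$
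i.i.d. symmetric variables with values in $\{-1,0,1\}$, each being nonzero with probability $1/k$. With
$v:=m/k\geq 1$, we thus have $\E[Z^2]=v$ and $\E[Z^4]\leq v+3v^2\leq 4v^2$. By H\"older's inequality,
$\E[|Z|]\geq\E[Z^2]^{3/2}/\E[Z^4]^{1/2}\geq\sqrt v/2$, whence $\lambda\geq\frac12\sqrt{k/m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainmom}]
The first inequality is contained in Lemma \ref{scales}.

\vip

{\bf Step 1.} We check that
\begin{equation}\label{onescale}
\cD_p(k)\leq 2p\sqrt{N/k}\;e_p(N)\quad\hbox{for all $k\leq N$.}
\end{equation}
Consider a $k$-splitting, apply Lemma \ref{counts} with $m=N$ and call $\hat\mu$ the empirical measure of
$Y_1,\dots,Y_N$. Then $\E[\hat\mu|H]=(1-\lambda)\mu+\lambda\nu_H$. By Lemma \ref{dil}-(a) and \eqref{conv},
$$
\cT_p(\mu,\nu_H)\leq (p/\lambda)^p\,\cT_p(\mu,\E[\hat\mu|H])\leq (p/\lambda)^p\,\E[\cT_p(\mu,\hat\mu)|H].
$$
Taking expectations, we find $\|\cW_p(\nu_H,\mu)\|_p\leq (p/\lambda)e_p(N)$, and \eqref{onescale} follows.

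\vip

{\bf Step 2.} Let $k\leq N$ and let $r\geq 0$ be such that $N\leq 2^rk<2N$. By Lemma \ref{scales} and
\eqref{onescale},
$$
e_p(k)\leq e_p(N)\Big(1+2p\sqrt{N/k}\,\sum_{i=0}^{r-1}2^{-i/2}\Big)
=e_p(N)\Big(1+\kappa p\sqrt{N/k}-\kappa p\sqrt{N/(2^rk)}\Big),
$$
where $\kappa:=2/(1-2^{-1/2})=4+2\sqrt2<7$. Since $\kappa p\sqrt{N/(2^rk)}\geq\kappa/\sqrt2\geq 1$, the proof is
complete.
\end{proof}

\section{The cost of the algorithm}\label{up}

For a nonempty $F\subset\{1,\dots,N\}$, we put $\sigma_F:=(\#F)^{-1}\sum_{i\in F}\delta_{s_i}$. Under $\cA_*$, the
free servers do depend on the past requests. The point of the next lemma is that this dependence disappears
when the order of these requests is forgotten.

\begin{lem}\label{fair}
Under $\cA_*$, for each $t\leq N$, the set $F_t$ is uniformly distributed among the subsets of $\{1,\dots,N\}$
with $N-t+1$ elements, and $\E[d(X_t,s_{I_t})^p]=\E[\cT_p(\mu_t,\sigma_{F_t})]$.
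\end{lem}

\begin{proof}
We show by induction that $F_t$ is uniform and independent of $\mu_{t-1}$, with the convention $\mu_0=0$. This
is clear for $t=1$. Assume that it holds for some $t\leq N$. Since $X_t$ is independent of $(F_t,\mu_{t-1})$, the
three variables $F_t$, $\mu_{t-1}$ and $X_t$ are independent. Hence $F_t$ is independent of $(\mu_t,X_t)$.

By exchangeability, the conditional law of $X_t$ given $\mu_t$ is $\mu_t$. By the above, this is also its
conditional law given $(\mu_t,F_t)$. As $\xi_t$ is a function of $(\mu_t,F_t)$, Definition \ref{rule} shows that
the conditional law of $(X_t,I_t)$ given $(\mu_t,F_t)$ is $\xi_t$. This proves the formula for the cost. It also
shows that, given $(\mu_t,F_t)$, the index $I_t$ is uniform on $F_t$. Since $F_t$ is uniform and independent of
$\mu_t$, the same is true of $F_{t+1}=F_t\setminus\{I_t\}$.
\end{proof}

The two following comparisons are elementary. Similar arguments are used in \cite{ggpw,yy} to deal with
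arbitrary servers.

\begin{lem}\label{comp}
(a) Let $\sigma$ be a random element of $\cP_p(E)$ taking finitely many values and independent of $\mu_m$. Then
$e_p(m)\leq 2\|\cW_p(\mu_m,\sigma)\|_p$. In particular, $e_p(N)\leq 2(\OPT_p/N)^{1/p}$.

(b) If $F$ is a uniform subset of $\{1,\dots,N\}$ with $k$ elements, then
$$\|\cW_p(\sigma_F,\mu)\|_p\leq e_p(k)+(\OPT_p/N)^{1/p}.$$
\end{lem}

\begin{proof}
For (a), note that $\cT_p(\mu,\sigma)\leq\E[\cT_p(\mu_m,\sigma)|\sigma]$ by \eqref{conv}, and use the triangle
inequality. The choice $m=N$ and $\sigma=\sigma_{\{1,\dots,N\}}$ gives the last assertion, because a matching
defines a coupling.

For (b), we may take $F$ independent of the requests. Let $\pi$ be the first permutation, in lexicographic
order, achieving the minimum in the definition of $\OPT_p$. Given the requests, $\pi(F)$ is a uniform subset
with $k$ elements. Thus $\rho:=k^{-1}\sum_{i\in F}\delta_{X_{\pi(i)}}$ has the same law as $\mu_k$. Moreover,
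$$
\E[\cT_p(\sigma_F,\rho)]\leq\frac1k\,\E\Big[\sum_{i\in F}d(X_{\pi(i)},s_i)^p\Big]=\frac{\OPT_p}N ,
$$
and we conclude by the triangle inequality.
\end{proof}

\begin{prop}\label{upper}
For all $p\geq 1$, we have $\cC_p(\cA_*)\leq 3^{p-1}\big(\OPT_p+2\sum_{k=1}^Ne_p(k)^p\big)$.
\end{prop}

\begin{proof}
By Lemmas \ref{fair} and \ref{comp}-(b),
$$
\|d(X_t,s_{I_t})\|_p\leq\|\cW_p(\mu_t,\mu)\|_p+\|\cW_p(\mu,\sigma_{F_t})\|_p
\leq e_p(t)+e_p(N-t+1)+(\OPT_p/N)^{1/p}.
$$
We raise this to the power $p$ and sum over $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainratio}]
Theorem \ref{mainmom} and Lemma \ref{comp}-(a) yield
\begin{equation}\label{sum}
\sum_{k=1}^Ne_p(k)^p\leq (14p)^p\,\OPT_p\;N^{p/2-1}\sum_{k=1}^Nk^{-p/2}.
\end{equation}
The factor $N^{p/2-1}\sum_{k\leq N}k^{-p/2}$ is at most $2/(2-p)$ if $p<2$, at most $1+\log N$ if $p=2$ and at
most $N^{p/2-1}p/(p-2)$ if $p>2$. It remains to apply Proposition \ref{upper}. For $p=1$, the ratio we find is
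$1+2\times14\times2=57$.
\end{proof}

\begin{rk}
If $\mu$ is known, one can replace $\mu_t$ by $\mu$ in Definition \ref{rule} and draw $I_t$ from the conditional
law of $\xi_t$ given $X_t$. This is essentially the algorithm of \cite{ggpw}. The term $e_p(t)$ then disappears
from the proof of Proposition \ref{upper}, and the ratio is at most $29$ when $p=1$.
\end{rk}

\section{The lower bound in the quadratic case}\label{low}

In this section, $p=2$ and $\cA$ is an arbitrary online algorithm. We set $\ell_t:=d(X_t,s_{I_t})$ and
$\cC:=\cC_2(\cA)$, which is finite. Counting time from the end, we also put, for $i,m\in\{1,\dots,N\}$,
$$
b_i:=\|\ell_{N-i+1}\|_2\quad\hbox{and}\quad \beta_m:=\frac1m\sum_{i=1}^mb_i,\quad\hbox{so that}\quad
\cC=\sum_{i=1}^Nb_i^2 .
$$
All we will use about $\cA$ is that, for each $m$, the set $F_{N-m+1}$ of the servers given to the last $m$
requests is chosen before these requests are drawn. Lemma \ref{comp}-(a), applied to the empirical measure of
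these requests, already shows that
\begin{equation}\label{last}
m\,e_2(m)^2\leq 4\,\cC\quad\hbox{for all $m\leq N$.}
\end{equation}
Summing \eqref{last} over the scales would lose a factor $\log N$. The next estimate avoids this loss, because
its main term involves the mean of the $b_i$'s instead of their quadratic mean.

\begin{lem}\label{key}
For all $1\leq k\leq m\leq N$, we have $k\,\cD_2(k)^2\leq 128\,m\beta_m^2+16\sqrt{k/m}\;\cC$.
\end{lem}

\begin{proof}
Fix a $k$-splitting of $\mu$ and let $T:=\{N-m+1,\dots,N\}$. We take for $(X_t)_{t\in T}$ the variables
$Y_1,\dots,Y_m$ of Lemma \ref{counts}, built together with $H$ independently of the earlier requests and of the
seed. This does not change the law of the run of $\cA$, and $H$ is independent of $F_{N-m+1}$. Let $\tau$ be
uniform on $T$ and independent of everything else.

\vip

{\bf Step 1.} We fix a half $h$ and build a coupling of $\mu$ and $(1-\lambda)\mu+\lambda\nu_h$. Since
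$\{I_t:t\in T\}=F_{N-m+1}$, we have, for each server $i$,
$$
\P(I_\tau=i\,|\,H=h)=\frac1m\P(i\in F_{N-m+1}\,|\,H=h)=\frac1m\P(i\in F_{N-m+1})=\P(I_\tau=i).
$$
We can thus glue the law of $(X_\tau,I_\tau)$ under $\P$ and its law under $\P(\cdot|H=h)$ along their second
marginal. We obtain $(U,V,I)$ such that $(U,I)$ has the first of these laws and $(V,I)$ has the second. Put
$A:=d(U,s_I)$ and $B:=d(V,s_I)$. Then $d(U,V)\leq A+B$, the law of $U$ is $\mu$ and that of $V$ is
$(1-\lambda)\mu+\lambda\nu_h$.

\vip

{\bf Step 2.} We estimate the four norms of Lemma \ref{dil}-(b). Set $q_t(h):=\E[\ell_t^2|H=h]^{1/2}$. The pair
$(V,B)$ is distributed as $(X_\tau,\ell_\tau)$ under $\P(\cdot|H=h)$. Under this probability, the requests $X_t$,
$t\in T$, all have the same law, so that $\tau$ is independent of $X_\tau$. Hence
$\E[B|V]=m^{-1}\sum_{t\in T}g_t(V)$, where $g_t(x):=\E[\ell_t|X_t=x,H=h]$, and $\|g_t(V)\|_2\leq q_t(h)$. Therefore
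$$
\|\E[B|V]\|_2\leq\frac1m\sum_{t\in T}q_t(h)\quad\hbox{and}\quad\|B\|_2^2=\frac1m\sum_{t\in T}q_t(h)^2 .
$$
The same argument under $\P$ gives $\|\E[A|U]\|_2\leq\beta_m$ and $\|A\|_2^2\leq\cC/m$.

\vip

{\bf Step 3.} By Lemma \ref{dil}-(b), for each half $h$,
$$
\cW_2(\mu,\nu_h)\leq\frac2\lambda\Big(\beta_m+\frac1m\sum_{t\in T}q_t(h)\Big)
+\frac1{\sqrt\lambda}\Big(\sqrt{\frac\cC m}+\Big(\frac1m\sum_{t\in T}q_t(h)^2\Big)^{1/2}\Big).
$$
We choose $h=H$ and take $L^2$-norms. Since $\|q_t(H)\|_2=\|\ell_t\|_2$ and $\lambda\geq\frac12\sqrt{k/m}$,
$$
\|\cW_2(\mu,\nu_H)\|_2\leq\frac{4\beta_m}\lambda+2\sqrt{\frac{\cC}{\lambda m}}
\leq 8\sqrt{\frac mk}\,\beta_m+\Big(\frac{8\,\cC}{\sqrt{km}}\Big)^{1/2}.
$$
The result follows by taking the supremum over the splittings and using $(x+y)^2\leq 2x^2+2y^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainopt}]
The upper bound is given by Proposition \ref{upper}. Since $\cC_p(\cA)\geq\OPT_p$, the lower bound follows from
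\eqref{sum} when $p<2$. When $p=2$, we have to show that $\sum_{k\leq N}e_2(k)^2\leq C\,\cC$. Here and below,
$C$ denotes a universal constant whose value may vary. Let $L$ be the integer such that $2^L\leq N<2^{L+1}$.

\vip

{\bf Step 1.} We first prove a dyadic form of Hardy's inequality. By the Cauchy-Schwarz inequality and since
$\sum_{i\leq m}i^{-1/2}\leq 2\sqrt m$, we have $m\beta_m^2\leq 2\sum_{i\leq m}\sqrt{i/m}\;b_i^2$. Thus
$$
\sum_{l=0}^L2^l\beta_{2^l}^2\leq 2\sum_{i=1}^Nb_i^2\sum_{l\,:\,2^l\geq i}\sqrt{i/2^l}\leq 7\,\cC .
$$

{\bf Step 2.} For $0\leq j<L$, we apply Lemma \ref{key} with $k=2^j$ and $m=2^{l(j)}$, where
$l(j):=\lceil (j+L)/2\rceil$. The map $j\mapsto l(j)$ takes each value at most twice, and
$\sqrt{k/m}\leq 2^{-(L-j)/4}$. By Step 1,
$$
\sum_{j=0}^{L-1}2^j\cD_2(2^j)^2\leq 256\sum_{l=0}^L2^l\beta_{2^l}^2+16\,\cC\sum_{j=0}^{L-1}2^{-(L-j)/4}\leq C\,\cC .
$$

{\bf Step 3.} Put $x_j:=2^{j/2}\cD_2(2^j)$ for $0\leq j<L$ and $x_L:=2^{L/2}e_2(2^L)$. By Step 2 and \eqref{last},
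$\sum_{j=0}^Lx_j^2\leq C\,\cC$. Lemma \ref{scales} tells us that
$$
2^{j/2}e_2(2^j)\leq\sum_{i=j}^L2^{-(i-j)/2}x_i\quad\hbox{for all $0\leq j\leq L$.}
$$
Using that $e_2$ is nonincreasing and then Young's convolution inequality, we obtain
$$
\sum_{k=1}^Ne_2(k)^2\leq\sum_{j=0}^L2^je_2(2^j)^2\leq\frac1{(1-2^{-1/2})^2}\sum_{j=0}^Lx_j^2\leq C\,\cC ,
$$
which is the required bound.
\end{proof}

\end{document}
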